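# Approximation Schemes for First-Price Auctions that have Affiliated Signals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard model of a first-price auction with correlated information assumes that the bidders' signals are *affiliated*, and lets each bidder's value depend on all the signals. Monotone equilibria exist in this model even for asymmetric bidders, and we study the problem of computing them. The best previous algorithm requires private values and takes time exponential in $1/\epsilon$. We give a fully polynomial-time approximation scheme for every constant number of bidders. It allows asymmetry, interdependent values, risk aversion and a continuum of bids. For private values it extends to any number of bidders who fall into a constant number of symmetric groups. The method adapts a dynamic program of Goldberg, Goldberg, Krysta and Ventre for ranking games. We also show that affiliation cannot be dropped: with an arbitrary prior, finding an $\epsilon$-equilibrium is PPAD-complete for a constant $\epsilon$, already with two bidders and three bids.

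## 1 Introduction

We consider sealed-bid auctions of one item, in which the highest bidder wins and pays her bid. Each bidder first observes a private *signal*. The signals are positively correlated, in the sense known as *affiliation*, and the worth of the item to a bidder may depend on all of them. A strategy maps signals to bids, and we seek an approximate Bayes–Nash equilibrium.

As an illustration, suppose that a few firms bid for an oil lease, each having run its own survey. A good survey tells a firm that the tract is valuable, and also that its rivals are likely to bid high. Winning is bad news, since it suggests that the other surveys were poor. The firms may differ in their costs, in the quality of their surveys and in their attitudes to risk.

### 1.1 Motivation

Milgrom and Weber [17] introduced this model and solved it for symmetric bidders. For asymmetric bidders, Athey [1] and Reny and Zamir [19] proved that equilibria in monotone strategies exist. Their proofs use fixed-point theorems and do not give efficient algorithms.

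Asymmetry matters most when bidders are few, so we regard their number as a constant. The size of an instance is then governed by the numbers of signals and bids. The problem is whether an $\epsilon$-equilibrium can be found in time polynomial in this size and in $1/\epsilon$, that is, whether there is a *fully polynomial-time approximation scheme* (FPTAS). To our knowledge this was open even for two bidders with affiliated private values.

### 1.2 Related work

The closest result is due to Filos-Ratsikas, Giannakopoulos, Hollender and Kokkalis [8]. For affiliated *private* values they give a polynomial-time approximation scheme (PTAS), provided that the number of bidders is constant or that the bidders are suitably symmetric. It thins the bid set to $O(1/\epsilon)$ bids and then enumerates, which takes time exponential in $1/\epsilon$. They also give an algorithm for symmetric bidders with a dense bid set, and they later obtained efficient algorithms for independent, identically distributed values [9].

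For independent values, Chen and Peng [5] give a PTAS for any number of bidders. Filos-Ratsikas et al. [10] give a high-precision algorithm when the numbers of bidders and of bids are both constant. There is also a large numerical literature, using differential equations [16] or learning dynamics [3, 13]. We know of no polynomial-time guarantee for asymmetric bidders with interdependent values.

On the negative side, PPAD-hardness is known for subjective priors [10] and for a non-standard tie-breaking rule [5]. Chen, Chen, Cui, Pires and Stockwell [4] recently proved it for correlated priors with three bids. In their reduction the number of bidders grows with the instance. Bertrand networks [2] are a related model with continuous prices, whose complexity is studied by Hajiaghayi and Shin [12].

Our main tool comes from Goldberg, Goldberg, Krysta and Ventre [11], who give an FPTAS for contests with a constant number of players. The payoff from a score depends only on the opponents' cumulative probabilities at that score. They round these cumulative probabilities and sweep through the scores by dynamic programming, in the manner of Kearns, Littman and Singh [15]. Their games have complete information, so one number per player records the best payoff met so far.

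### 1.3 Our contribution

Table 1 lists our results. The approximation schemes apply to finite signal sets, and to continuous signals under the conditions of Theorem 3.

| Prior | Values | Bidders | Bids | Result |
|---|---|---|---|---|
| affiliated | interdependent | $O(1)$ | $[0,1]$ | FPTAS (Thm. 2) |
| affiliated | interdependent | $O(1)$ | finite, ties by priority | FPTAS (Thm. 1) |
| affiliated | private | any, in $O(1)$ groups | finite or $[0,1]$ | FPTAS (Thms. 1, 2) |
| arbitrary | private | 2 | three bids | PPAD-complete (Thm. 4) |

*Table 1: Summary of results. Ties are broken uniformly unless stated otherwise.*

The obstacle to using the sweep of [11] is that the best payoff met so far is now a function of the signal, and there are exponentially many such functions. We replace it by a local test. For every signal, the test compares each bid with the nearest bids, on either side, that the bidder actually uses. A profile that passes is an approximate equilibrium under any prior. Affiliation is needed only to prove that some rounded profile passes.

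## 2 Model, notation and examples

### 2.1 Definitions and notation

Vectors are compared coordinatewise, and $y^+$ denotes $\max\{y,0\}$.

**Definition 1.** An *auction* has $n\ge2$ bidders and a bid set $B\subseteq[0,1]$ that contains $0$. A vector of signals $t\in\{1,\dots,K\}^n$ is drawn from a prior $f$, and bidder $i$ observes $t_i$. Each signal has positive marginal probability. If $i$ wins with bid $b$, her payoff is $u_i(b,t)\in[-1,1]$. Losers receive $0$. We assume:

- **(A1)** $u_i(b,t)$ is nondecreasing in $t$ and strictly decreasing in $b$, and $u_i(0,t)\ge0$.
- **(A2)** For $b<b'$, the difference $u_i(b',t)-u_i(b,t)$ is nondecreasing in $t$.

The prior is *affiliated* if $f(t\vee t')f(t\wedge t')\ge f(t)f(t')$ for all $t,t'$. Values are *private* if $u_i$ depends on $t$ only through $t_i$.

The main case is $u_i=v_i(t)-b$, for a nondecreasing value $v_i(t)\in[0,1]$. Applying a concave, strictly increasing function that fixes $0$ models risk aversion, and it preserves (A1) and (A2). We allow $f$ to have zeros. Nothing changes if bidders have different numbers of signals.

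Under *uniform* tie-breaking, the winner is a uniformly random highest bidder. Under *priority* tie-breaking, the winner is the highest bidder with the largest index.

**Definition 2.** An auction with finite $B$ is *admissible* if its prior is affiliated and either

- ties are broken by priority, or
- values are private and ties are broken uniformly.

In the second case, it has *$g$ groups* if the bidders can be split into $g$ classes such that the members of a class have the same $u_i$, and $f$ is invariant under permuting them.

For constant $n$, the prior and the payoffs are given as tables of rationals. For an auction with groups, the prior may instead be given as a weighted list of product distributions, such as points or boxes. The list is understood to be averaged over all permutations within groups.

### 2.2 Exact and approximate equilibria

A strategy gives each signal a distribution over bids. It is *monotone* if no bid used by a signal exceeds a bid used by a higher signal.

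A profile of strategies is an *$\epsilon$-equilibrium* if, for every bidder $i$ and signal $x$, each bid that $x$ uses is within $\epsilon$ of optimal, conditional on $t_i=x$. The case $\epsilon=0$ is an exact equilibrium. This well-supported notion implies the weaker one in [4], which bounds the average loss of each signal.

A bid $b$ is an *overbid* for $x$ if $u_i(b,t)<0$ for every $t$ with $t_i=x$. Overbids are customarily forbidden when values are private.

### 2.3 Two examples

The first example shows that a local test cannot just compare adjacent bids.

**Example 1.** Let $B=\{0,\frac14,\frac12,\frac34\}$, with uniform ties. A bidder of value $1$ faces an opponent who always bids $\frac12$. Her payoffs are $0,0,\frac14,\frac14$. The bid $0$ is as good as its neighbour, but it is far from optimal.

In exact arguments one usually checks only the signal at which a bidder switches bids. The second example shows that this fails for approximate equilibria.

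**Example 2.** Let $f(1,1)=f(2,2)=\frac{1-\theta}2$ and $f(1,2)=f(2,1)=\frac\theta2$, for small $\theta>0$. This prior is affiliated. Bidder 1 always has value $1$. Bidder 2 bids $\frac18$ on signal $1$ and $\frac34$ on signal $2$. By bidding $\frac14$ in place of $0$, bidder 1 gains $\frac34\theta$ on her high signal, but $\frac34(1-\theta)$ on her low signal. So the high signal is almost content with the low bid, while the low signal is not.

## 3 Algorithms and proofs

Section 3.1 describes strategies by cumulative probabilities. Section 3.2 constructs an equilibrium of a perturbed auction, which is used only in the analysis. Section 3.3 gives the algorithm, and Sections 3.4 and 3.5 extend it to continuous bids and signals. Section 3.6 proves the lower bound.

In Sections 3.1–3.3 the auction is admissible and has bids $0=b_1<\dots<b_m$. We call $\ell$ the *level* of $b_\ell$.

### 3.1 Cuts and rounding

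Give bidder $i$ a *position* $s_i$, drawn uniformly from $(t_i-1,t_i]$ and independently of everything else. The vector of positions has density $f(\lceil s\rceil)$, which is affiliated if $f$ is. As in [1], a monotone strategy is a sequence of *cuts*
$$0=q_i^0\le q_i^1\le\dots\le q_i^m=K,$$
where $i$ bids $b_\ell$ when $q_i^{\ell-1}<s_i\le q_i^\ell$. Bidder $i$ *uses* level $\ell$ if $q_i^{\ell-1}<q_i^\ell$.

Given a profile $q$, let $U_i(\ell,x)$ be the expected payoff to $i$ from bidding $b_\ell$ on signal $x$. The *column* at level $\ell$ is the list $C_\ell=(q_j^{\ell-1},q_j^\ell)_{j=1}^n$.

**Observation 1.** The payoff $U_i(\ell,x)$ depends on $q$ only through $C_\ell$, and it can be computed in polynomial time. Moving every cut by at most $\gamma$ changes it by at most $n\gamma$.

*Proof.* On signal $t_j$, bidder $j$ bids at most $b_\ell$ with probability $a_j^\ell=\min\{1,(q_j^\ell-t_j+1)^+\}$. Given $t$, the probability that $i$ wins with $b_\ell$ is
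$$\prod_{j<i}a_j^\ell\prod_{j>i}a_j^{\ell-1}\qquad\text{or}\qquad\int_0^1\prod_{j\ne i}\bigl((1-\lambda)a_j^{\ell-1}+\lambda a_j^\ell\bigr)\,d\lambda ,$$
under priority and uniform tie-breaking respectively. For the second formula, break ties by independent uniform labels and condition on the label $\lambda$ of $i$. Each factor lies in $[0,1]$ and moves by at most $\gamma$, which gives the error bound.

For a table, we sum over $t$. For a listed product distribution, we replace each factor by its expectation and integrate a polynomial in $\lambda$. Permutations within groups are handled by averaging over the member of the group whose role $i$ takes. ∎

**Observation 2.** Let $1/\gamma$ be an integer, and obtain $\tilde q$ from $q$ by rounding each cut down to a multiple of $\gamma$. If a signal uses a level under $\tilde q$, then it uses that level under $q$. For every integer $x$, we have $\tilde q_i^\ell<x$ if and only if $q_i^\ell<x$.

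*Proof.* Rounding is monotone and fixes the integers. So it rounds each probability $a_j^\ell$ down to a multiple of $\gamma$, and equal probabilities stay equal. The last statement holds because $x$ is a multiple of $\gamma$. ∎

We use two standard facts about affiliation.

- **(F1)** A product of affiliated nonnegative functions is affiliated, and summing out a variable preserves affiliation [14].
- **(F2)** Let $p$ be a positive affiliated density on a box, and let $\varphi$ be bounded and nondecreasing. The conditional expectation of $\varphi$ given a sub-box is nondecreasing in the endpoints of the sides of the sub-box. A side may be a single point [17, Theorem 5].

### 3.2 A perturbed auction

Fix $\eta\in(0,1)$. We change the auction in three ways.

1. The prior becomes $f_\eta(t)\propto\sum_r f(r)\prod_j\eta^{(t_j-r_j)^2}$. This is positive, it is affiliated by (F1), and it tends to $f$ as $\eta\to0$.
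2. The winner's payoff becomes $\hat u_i(b,s)=u_i(b,\lceil s\rceil)+\eta s_i$. Conditions (A1) and (A2) still hold, with $s$ in place of $t$.
3. We consider only profiles with $q_j^1\ge\eta$ for all $j$.

Let $H_i(\ell,\sigma)$ and $V_i(\ell,\sigma)$ be the winning probability and the expected payoff of $i$ in this auction, when she bids $b_\ell$ from position $\sigma$. Then $V_i(1,\sigma)\ge0$. For $\ell\ge2$ we have $H_i(\ell,\sigma)>0$, because all her opponents may bid $0$. Since every signal has positive probability under $f$,
$$V_i(\ell,\sigma)-U_i(\ell,\lceil\sigma\rceil)\longrightarrow0\quad\text{as }\eta\to0,\ \text{ uniformly in }\sigma\text{ and }q.\tag{1}$$

The next lemma is a normalised form of the single-crossing properties of Athey [1] and of Reny and Zamir [19]. The partition into boxes in its proof comes from [19].

**Lemma 1.** For levels $k<\ell$, the function
$$G(\sigma)=\frac{V_i(\ell,\sigma)-V_i(k,\sigma)^+}{H_i(\ell,\sigma)}$$
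is nondecreasing.

*Proof.* Suppose first that ties are broken by priority. Then $b_k$ wins when the opponents' positions lie in a box $A=\prod_j(0,c_j]$, and $b_\ell$ wins on a box $A'=\prod_j(0,c'_j]$, where $c_j\le c_j'$. Split $A'$ into boxes indexed by $y\in\{0,1\}^{n-1}$, where $y_j=1$ means $s_j>c_j$, and discard the empty ones. The box with index $0$ is $A$.

By (F2), the function $W(y,\sigma)=\mathbb E[\hat u_i(b_\ell,s)\mid y,\ s_i=\sigma]$ is nondecreasing in $(y,\sigma)$. Put $\psi(y,\sigma)=W(y,\sigma)$ for $y\ne0$. If $A$ is nonempty, put
$$\begin{aligned}\psi(0,\sigma)&=W(0,\sigma)-\bigl(\mathbb E[\hat u_i(b_k,s)\mid A,\sigma]\bigr)^+\\&=\min\bigl\{W(0,\sigma),\ \mathbb E[\hat u_i(b_\ell,s)-\hat u_i(b_k,s)\mid A,\sigma]\bigr\}.\end{aligned}$$
By (A2) and (F2), both terms in the minimum are nondecreasing in $\sigma$. Also $\psi(0,\sigma)\le W(0,\sigma)\le W(y,\sigma)$. Hence $\psi$ is nondecreasing in $(y,\sigma)$, and so it is a nondecreasing function of the positions. Finally $G(\sigma)=\mathbb E[\psi\mid A',\sigma]$, which is nondecreasing by (F2).

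Now suppose that values are private and ties are uniform. Let $w$ and $w'$ be the probabilities of winning with $b_k$ and with $b_\ell$, as functions of the opponents' positions. On the box where $w'>0$, we have $w'=1/(1+N)$, where $N$ counts the opponents who bid $b_\ell$. Since $1/(1+N)$ is log-convex in $N$, the function $w'$ is affiliated on this box. So the density $p\propto f_\eta(\lceil s\rceil)\,w'$ is affiliated too.

Wherever $w>0$ we have $w'=1$. Therefore
$$\rho(\sigma):=H_i(k,\sigma)/H_i(\ell,\sigma)=\mathbb E_p[w\mid s_i=\sigma].$$
As $w$ is nonincreasing, (F2) shows that $\rho(\sigma)\in[0,1]$ is nonincreasing.

Write $\alpha=\hat u_i(b_\ell,\sigma)$ and $\beta=\hat u_i(b_k,\sigma)$. Then
$$G=\alpha-\rho\beta^+=\min\{\alpha,\ (1-\rho)\alpha+\rho(\alpha-\beta)\}.$$
The first expression is nonincreasing in $\rho$. For fixed $\rho$, the second is nondecreasing in $\sigma$, by (A1) and (A2). ∎

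**Lemma 2.** There is a profile $q$ with $q_j^1\ge\eta$ for all $j$ that has the following property. For every $i$ and almost every $\sigma>\eta$, the level prescribed at $\sigma$ is the unique maximiser of $V_i(\cdot,\sigma)$. If the auction has groups, the members of a group may be given equal cuts.

*Proof.* Let $Q$ be the compact convex set of profiles with all $q_j^1\ge\eta$, and with equal cuts within groups where applicable. Fix $q\in Q$ and a bidder $i$.

For $k<\ell$, the difference $V_i(\ell,\sigma)-V_i(k,\sigma)$ is affine in $\sigma$ on each interval $(x-1,x]$, with slope $\eta\,(H_i(\ell,x)-H_i(k,x))$. If this slope is zero, the two bids win on the same event. That event has positive probability, so the difference is negative by (A1). Hence the maximiser is unique at all but finitely many positions.

The maximiser is nondecreasing where it is unique. To see this, let $\ell$ be the unique maximiser at $\sigma$, and let $k<\ell$. Then $V_i(\ell,\sigma)$ exceeds both $V_i(k,\sigma)$ and $V_i(1,\sigma)\ge0$, so $G(\sigma)>0$. By Lemma 1, level $\ell$ is strictly better than $k$ at every higher position.

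Let $r_i^\ell(q)$ be the measure of the set of positions whose maximiser is at most $\ell$. A unique maximiser is unaffected by a small enough change in $q$. So $r_i^\ell$ is continuous, by dominated convergence. Replacing each $q_i^\ell$ with $\ell\ge1$ by $\max\{\eta,r_i^\ell(q)\}$ therefore defines a continuous map from $Q$ to itself. Brouwer's theorem gives a fixed point, and it has the required property. ∎

### 3.3 FPTAS for a constant number of bidders

Fix a profile and a bidder $i$. Let $\mathrm{prev}(\ell)$ be the highest level below $\ell$ that $i$ uses, and let $\mathrm{next}(\ell)$ be the lowest level above $\ell$ that she uses.

**Definition 3.** The profile is *$\delta$-consistent* if the following hold for every bidder $i$, level $\ell$ and signal $x$.

- **(C1)** If $x-1<q_i^{\ell-1}$, then $U_i(\ell,x)\le U_i(\mathrm{prev}(\ell),x)^++\delta$.
- **(C2)** If $x>q_i^\ell$, then $U_i(\ell,x)^+\le U_i(\mathrm{next}(\ell),x)+\delta$.
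- **(C3)** If $x$ uses level $\ell$, then $b_\ell$ is not an overbid for $x$.

The hypothesis of (C1) says that $x$ sometimes bids below $b_\ell$, so $\mathrm{prev}(\ell)$ exists. Likewise $\mathrm{next}(\ell)$ exists in (C2).

By Observation 1, bidder $i$'s conditions at level $\ell$ involve only three columns. The algorithm carries these along. A *record* is either the symbol "none" or a pair consisting of a level and a column.

> **Algorithm 1.** The input is an admissible auction and $\epsilon\in(0,1)$.
>
> 1. Put $\delta=\epsilon/m$ and $\gamma=1/\lceil3n/\delta\rceil$. Consider only columns whose entries are multiples of $\gamma$ in $[0,K]$ and satisfy $q_j^{\ell-1}\le q_j^\ell$.
> 2. Build a graph with layers $1,\dots,m$. A vertex of layer $\ell$ consists of a column $C_\ell$ and two records $P_i,N_i$ for each bidder $i$. In layer $1$, require $q_i^0=0$ and $P_i=$ none. In layer $m$, require $q_i^m=K$ and $N_i=$ none.
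> 3. Test (C1)–(C3) at each vertex, for all $i$ and $x$. Read $\mathrm{prev}(\ell)$ and its column from $P_i$, and read $\mathrm{next}(\ell)$ and its column from $N_i$. Delete the vertex if a test fails or needs a record that is "none".
> 4. Join $(C_\ell,P,N)$ to $(C_{\ell+1},P',N')$ if the columns agree on all the cuts $q_j^\ell$ and, for each $i$:
>    - $P_i'=(\ell,C_\ell)$ if $i$ uses level $\ell$, and $P_i'=P_i$ otherwise;
>    - $N_i=(\ell+1,C_{\ell+1})$ if $i$ uses level $\ell+1$, and $N_i=N_i'$ otherwise.
> 5. Find a path from layer $1$ to layer $m$, and output its cuts.
>
> If the auction has groups, keep one set of cuts and records for each group.

Along any such path, the records $P_i$ are correct by forward induction, and the records $N_i$ are correct by backward induction. So the paths correspond exactly to the $\delta$-consistent profiles whose cuts are multiples of $\gamma$.

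**Theorem 1.** Algorithm 1 computes a monotone $\epsilon$-equilibrium, without overbids, of any admissible auction. Its running time is $(nmK/\epsilon)^{O(n^2)}$ times a polynomial in the input length. If the auction has $g$ groups, the exponent $O(n^2)$ can be replaced by $O(g^2)$.

We prove the theorem through two propositions and a count of the vertices.

**Proposition 1 (Approximation guarantee).** Every $\delta$-consistent profile is an $m\delta$-equilibrium.

*Proof.* Suppose that signal $x$ of bidder $i$ uses level $k$. Then $x-1<q_i^k$ and $x>q_i^{k-1}$. Write $U(\ell)$ for $U_i(\ell,x)$.

For $\ell>k$, condition (C1) applies and $k\le\mathrm{prev}(\ell)<\ell$. It gives $U(\ell)^+\le U(\mathrm{prev}(\ell))^++\delta$.

For $\ell<k$, condition (C2) applies and $\ell<\mathrm{next}(\ell)\le k$. It gives $U(\ell)^+\le U(\mathrm{next}(\ell))^++\delta$.

By induction on $|\ell-k|$, every level $\ell$ satisfies
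$$U(\ell)\le U(k)^++(m-1)\delta.$$
It remains to check that $U(k)^+\le U(k)+\delta$. If $k=1$, then $U(k)\ge0$ by (A1). Otherwise, (C2) at level $k-1$ gives $U(k)\ge-\delta$. ∎

**Proposition 2 (Correctness).** Step 5 always finds a path.

*Proof.* Choose $\eta<\gamma$ so small that the difference in (1) is at most $\delta/6$ in absolute value, and that every negative number among the $u_i(b_\ell,t)$ is less than $-\eta K$. Take $q$ from Lemma 2, and round it to $\tilde q$ as in Observation 2. We show that $\tilde q$ is $\delta$-consistent.

Below, $V_i$ refers to the perturbed auction with profile $q$. The payoffs $U_i$, and the levels prev and next, refer to the original auction with profile $\tilde q$. By Observation 1 and the choice of $\eta$,
$$|V_i(\ell,\sigma)-U_i(\ell,\lceil\sigma\rceil)|\le\delta/6+n\gamma\le\delta/2.\tag{2}$$

*Condition (C1).* Suppose $x-1<\tilde q_i^{\ell-1}$, and let $k=\mathrm{prev}(\ell)$. Then $\tilde q_i^k=\tilde q_i^{\ell-1}$, and this number is at least $\gamma$. Level $k$ is also used under $q$. Hence
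$$q_i^k>\max\{q_i^{k-1},\ x-1,\ \eta\}.$$
By Lemma 2, level $k$ is optimal at some position $\sigma^*>x-1$. In particular $V_i(\ell,\sigma^*)\le V_i(k,\sigma^*)^+$. Put $\sigma=\min\{\sigma^*,x\}$, so that $\lceil\sigma\rceil=x$. Lemma 1 gives $V_i(\ell,\sigma)\le V_i(k,\sigma)^+$, and (C1) follows from (2).

*Condition (C2).* Suppose $x>\tilde q_i^\ell$, and let $k=\mathrm{next}(\ell)$. Then $\tilde q_i^{k-1}=\tilde q_i^\ell<x$. Since $k\ge2$, Observation 2 gives
$$\eta\le q_i^{k-1}<\min\{q_i^k,x\}.$$
So level $k$ is optimal at some position $\sigma^*<x$. An optimal payoff is nonnegative, and hence $V_i(k,\sigma^*)\ge V_i(\ell,\sigma^*)^+$. By Lemma 1 the same inequality holds at position $x$, and (C2) follows from (2).

*Condition (C3).* The bid $0$ is never an overbid. If $x$ uses a level $k\ge2$ under $\tilde q$, then it does so under $q$. Thus $V_i(k,\sigma)\ge0$ for some $\sigma\in(x-1,x]$. It follows that $u_i(b_k,t)\ge-\eta K$ for some $t$ with $t_i=x$. By the choice of $\eta$, this payoff is nonnegative. ∎

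**Runtime.** There are at most $R=(K/\gamma+1)^{2n}$ columns. So each layer has at most $R(mR+1)^{2n}$ vertices, where $1/\gamma=O(nm/\epsilon)$. Each vertex and each possible edge is tested in polynomial time. With $g$ groups, both exponents $2n$ become $2g$. This proves Theorem 1. ∎

**Remarks.** The algorithm never computes $\eta$ or $f_\eta$. Also, the proofs treat one bidder's payoffs at a time. So for constant $n$, the theorem remains true if each bidder has her own affiliated prior, as with the subjective priors of [10].

### 3.4 Continuous bids

Now let $B=[0,1]$, with uniform tie-breaking. Assume that $u_i$ is $1$-Lipschitz in $b$, that $u_i(1,t)\le0$, and that $u_i$ can be evaluated at rational bids in polynomial time. All of this holds for $u_i=v_i(t)-b$.

With interdependent values, ties can destroy single crossing. Following [19], we avoid them by giving the bidders disjoint grids.

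**Theorem 2.** For every constant $n$, there is an FPTAS for monotone $\epsilon$-equilibria of affiliated auctions with $B=[0,1]$. For private values, there is an FPTAS for any number of bidders in a constant number of groups, and its output has no overbids.

*Proof.* Put $h=1/\lceil3/\epsilon\rceil$. Use Theorem 1 to find an $(\epsilon/3)$-equilibrium on the grid $\{0,h,\dots,1-h\}$, with priority tie-breaking. Then add $(i-1)h/n$ to every bid of bidder $i$. Now no two bidders ever tie, the winner is unchanged, and each payoff falls by at most $h$.

Fix $i$ and $x$, and let $M\ge0$ be the best payoff available to $x$ in the grid auction. We claim that no bid $\beta\in[0,1]$ earns more than $M+h$. Since $\epsilon/3+2h\le\epsilon$, the first statement follows from this claim.

If $\beta\ge1-h$, then $u_i(\beta,t)\le h$ and the claim holds. Otherwise let $b$ be the smallest grid point above $\beta$. Let $A'$ be the box of opponents' positions on which $b$ wins in the grid auction. At most one opponent ever bids exactly $\beta$. So the payoff from $\beta$ is an average of at most two terms $\mathbb E[u_i(\beta,t)\mathbf 1_A\mid x]$, where each $A$ is a box of the form $\prod_j(0,c_j]$ contained in $A'$. For each such term,
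$$\mathbb E[u_i(\beta,t)\mathbf 1_A\mid x]\ \le\ \mathbb E[u_i(b,t)\mathbf 1_A\mid x]+h\ \le\ \bigl(\mathbb E[u_i(b,t)\mathbf 1_{A'}\mid x]\bigr)^++h\ \le\ M+h.$$
To justify the middle inequality, first suppose that the prior is positive. If $A$ is empty there is nothing to prove. Otherwise, passing from $A$ to $A'$ does not decrease the probability of the box, and by (F2) it does not decrease the conditional mean of $u_i(b,t)$. For a general prior, apply this to $f_\eta$ and let $\eta\to0$.

For private values, use uniform tie-breaking on the same grid and do not shift the bids. The grid point $b$ wins at least as often as $\beta$, so the claim follows directly from the Lipschitz condition. ∎

### 3.5 Continuous signals

Suppose that signals range over $[0,1]$ and have an affiliated density $f$, and that (A1) and (A2) hold.

**Theorem 3.** The approximation schemes of Theorems 1 and 2 extend to each of the following cases, and they return *pure* monotone strategies.

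1. The payoffs are $u_i=t_i-b$, and $f$ is a weighted sum of uniform densities on listed half-open boxes. The list may be averaged within groups.
2. The number of bidders is constant, $f\ge1/L$, and $f$ and the $u_i$ are $L$-Lipschitz in $t$. They can be evaluated exactly at rational points in polynomial time. The running time is then also polynomial in $L$.

*Proof.* Put $\kappa=\epsilon/16$. Partition $[0,1]$ into intervals so that, on every product cell, $f$ is within a factor $1+\kappa$ of its value at the centre and each $u_i(b,\cdot)$ varies by at most $\kappa$. In case 1, it suffices to cut at the endpoints of the boxes and at the multiples of $\kappa$. In case 2, it suffices to take $O(L^2/\kappa)$ equal intervals.

Form a finite auction whose signals are the intervals, omitting those of probability zero. Give each cell a mass proportional to its volume times the density at its centre. Evaluate payoffs at its lower corner. Affiliation, (A1) and (A2) are all inherited. In case 1, the finite prior is again a listed mixture of product distributions.

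Compute an $(\epsilon/2)$-equilibrium of this auction. Then let the relative location of a signal within its interval determine its position, resolving endpoints in favour of a bid that the interval uses. This gives pure monotone strategies.

Conditional on any signal, the true density of the other signals is within a factor $(1+\kappa)^2$ of the density that the finite auction assumes. So the payoff from any bid changes by at most $3\kappa+\kappa$. We obtain an $(\epsilon/2+8\kappa)$-equilibrium, as required. ∎

### 3.6 Two bidders without affiliation

In this section a bidder's signal is her value $v$, and a winning bid $b$ earns $v-b$. Ties are broken uniformly and overbids are forbidden. This is the model of [4].

**Theorem 4.** There is a constant $\epsilon>0$ for which finding an $\epsilon$-equilibrium under an arbitrary finite prior is PPAD-complete, even with two bidders and $B=\{0,\frac1{30},\frac1{10}\}$. This also holds for the weaker notion of equilibrium in [4].

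As in Rubinstein's reduction for Bayesian games [20], the two bidders' values will be the vertices of a bipartite graph. As in [4], unequal weights will suppress unwanted feedback.

We reduce from Pure-Circuit, which is PPAD-complete [7, Theorem 2.1]. An instance is a set of nodes, each the output of exactly one gate. The task is to assign $0$, $1$ or $\bot$ to each node so that every gate is satisfied.

- A NOR gate must output $1$ if both inputs are $0$, and $0$ if either input is $1$.
- A PURIFY gate has one input and two outputs. At least one output must lie in $\{0,1\}$. If the input lies in $\{0,1\}$, both outputs must equal it.

By copying values through trees of PURIFY gates, we may assume that each node feeds at most one gate. We first restate the problem using thresholds, in the style of [18].

**Lemma 3.** The following problem is PPAD-hard. Each node $v$ has a set $I(v)$ of one or two inputs and a threshold $\theta_v\in\{\frac13,\frac23\}$. Each node is an input of at most two nodes. Find numbers $z_v\in[0,1]$ such that
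$$\sum_{u\in I(v)}z_u\ge\theta_v+\tfrac16\ \Rightarrow\ z_v=0,\qquad\qquad\sum_{u\in I(v)}z_u\le\theta_v-\tfrac16\ \Rightarrow\ z_v=1.\tag{3}$$

*Proof.* Read numbers strictly between $0$ and $1$ as $\bot$. A NOR gate is simulated by the threshold $\frac13$.

For a PURIFY gate with input $u$, add a node $\bar u$ with input $u$ and threshold $\frac13$. Let the two outputs read $\bar u$, with thresholds $\frac13$ and $\frac23$. If $z_{\bar u}\ge\frac12$, the first output is $0$. If $z_{\bar u}\le\frac12$, the second is $1$. If $z_u\in\{0,1\}$, then $z_{\bar u}=1-z_u$, and both outputs equal $z_u$. ∎

*Proof of Theorem 4.* We multiply values and bids by $30$, so that $B=\{0,1,3\}$. Call the signals *types*, and for now allow different types to have the same value.

For each node $v$, bidder 1 has types $A_v,E_v$ and bidder 2 has types $D_v,F_v$. Bidder 2 has two further types: $Z$, of value $0$, and $O$, of value $\frac52$. The prior gives each pair in the following table a probability proportional to its weight. All other pairs have probability zero.

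| Type | Value | Paired with (weight) |
|---|---|---|
| $D_v$ | $1+4\lvert I(v)\rvert/\theta_v$ | each $A_u$ with $u\in I(v)$ (1000) |
| $E_v$ | $3/2$ | $D_v$ (100), $Z$ (50) |
| $F_v$ | $3/2$ | $E_v$ (10) |
| $A_v$ | $1+10^{-4}$ | $F_v$ (1), $O$ (5000) |

The types $D_v$ have values between $7$ and $25$. Call all the other types *low*, since they can bid only $0$ or $1$. For a low type, let $z(\cdot)$ be the probability of bidding $1$. For $D_v$, let it be the probability of bidding $3$.

Consider a $10^{-5}$-equilibrium. Against a low opponent with parameter $z$, a type of value $a$ gains
$$\frac a2-1+\frac z2\quad\text{by bidding 1 in place of 0,}\qquad\frac{(a-1)z}2-2\quad\text{by bidding 3 in place of 1.}$$
The types $O$ and $D_v$ meet only low opponents. By the first formula, $O$ always bids $1$ and $D_v$ never bids $0$. Type $Z$ must bid $0$. Against $D_v$, a low type of value $a$ therefore gains $(a-1)(1-z(D_v))/2$ by bidding $1$ in place of $0$.

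Each remaining type has two bids to choose from. We add up its gain from the higher one over all its opponents, using the weights in the table. Write $\pm c$ for a term of absolute value at most $c$. The totals are
$$\begin{aligned}
D_v:&\quad \frac{2000\,|I(v)|}{\theta_v}\Bigl(\sum_{u\in I(v)}z(A_u)-\theta_v\pm0.1\Bigr),\\
E_v:&\quad 25\,\bigl(\tfrac12-z(D_v)\pm0.1\bigr),\\
F_v:&\quad 5\,\bigl(z(E_v)-\tfrac12\pm0.05\bigr),\\
A_v:&\quad \tfrac12\,\bigl(z(F_v)-\tfrac12\pm0.21\bigr).
\end{aligned}$$
In the first three lines, the error term comes from $E_v$, $F_v$ and $A_v$ respectively. In the last line, $F_v$ contributes $(z(F_v)-1+10^{-4})/2$ and $O$ contributes $\frac14$. The at most two types $D_w$ that read $A_v$ contribute between $0$ and $0.1$ in all.

Put $z_v=z(A_v)$, and suppose that $\sum_{u\in I(v)}z_u\ge\theta_v+\frac16$. The four lines give in turn
$$z(D_v)=1,\qquad z(E_v)=0,\qquad z(F_v)=0,\qquad z(A_v)=0.$$
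If instead the sum is at most $\theta_v-\frac16$, all four conclusions are reversed. At each step the weighted gain has absolute value at least $0.145$, and the type has total weight at most $7001$. So its conditional gain exceeds $2\cdot10^{-5}$ in absolute value, which justifies the step. Hence (3) holds.

To make the values distinct, raise them by distinct amounts below $10^{-6}$. The permitted bids are unchanged, and each conditional gain changes by less than $2\cdot10^{-6}$. So the argument still applies. Dividing by $30$ proves hardness for $\epsilon=10^{-5}/30$.

Finally we apply a standard conversion [6]. Suppose that every type has average loss at most $\kappa^2$. For each type, move the probability of all bids that lose more than $\kappa$ to a best permitted bid. At most $\kappa$ probability moves, so payoffs change by at most $\kappa$. The result is a $3\kappa$-equilibrium. This gives hardness for the weaker notion. That version lies in PPAD by [4], and the same conversion gives membership for ours. ∎

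## 4 Conclusions and further work

For a constant number of bidders, affiliated first-price auctions can be solved to inverse-polynomial accuracy in polynomial time. Without affiliation, two bidders and constant accuracy already give a PPAD-complete problem.

Several questions remain. The exponent of our algorithm is quadratic in the number of bidders, and it would need to be much smaller for practical use. We do not know whether the dependence on $\epsilon$ can be made polynomial in $\log(1/\epsilon)$. Our results also leave out interdependent values on a coarse bid grid with uniform tie-breaking. Proposition 1 still holds in that setting, but Lemma 1 does not cover it.
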